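\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qa}{\mathbb{Q}^{\rm alg}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\hr}{\hat{\rho}}
\newcommand{\cc}[1]{\overline{#1}^{\,\circ}}

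\title[Superrigidity in groups of finite Morley rank]{Superrigidity of arithmetic groups in groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-uniform $S$-arithmetic lattice of higher rank over a number field, such as $\SL_3(\Z)$ or $\SL_2(\Z[1/2])$, and let $G$ be any group of finite Morley rank. We prove that every homomorphism $\Gamma\to G$ virtually extends to a definable homomorphism of the ambient algebraic group, taken over an Artinian ring interpretable in $G$. In particular, the Cherlin--Zilber conjecture holds for every simple group in which $\Gamma$ has a definably dense image.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper proves a form of Margulis superrigidity in which the target is an arbitrary group of finite Morley rank, and uses it to establish a new case of the Cherlin--Zilber conjecture. Morley rank is a dimension on definable sets, modelled on the dimension of varieties; we refer to \cite{BN,ABC} for the general theory. Algebraic groups over algebraically closed fields have finite Morley rank, and the central problem of the subject is whether they account for all the simple examples.

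\begin{conjecture}[Cherlin--Zilber]\label{conj:CZ}
Every infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field.
\end{conjecture}

The conjecture is known in even and mixed type \cite{ABC} and in Morley rank $3$ \cite{Frecon}; see \cite{Tent} for a recent survey. One way to approach it is to find a subgroup whose abstract structure is understood, and to transfer that structure to the whole group. The subgroup need not be definable, but it should be \emph{dense}, that is, contained in no proper definable subgroup.

Hrushovski \cite{Hrushovski} suggested using the fixed points of a generic automorphism. When these form a pseudofinite group, U\u{g}urlu \cite{Ugurlu} obtained a dense (twisted) Chevalley subgroup. Karhum\"aki and U\u{g}urlu Kowalski \cite{KU} identified the ambient group with ${\rm PGL}_2(K)$ in Pr\"ufer $2$-rank $1$, assuming a supertight automorphism all of whose powers have pseudofinite fixed-point groups. The programme is continued in \cite{Karhumaki,KoU}.

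We ask how little is needed for such a transfer. It turns out that a finitely generated dense subgroup can suffice, with no automorphism, no restriction on the Pr\"ufer $2$-rank and no inductive hypothesis.

Let $k$ be a number field, $S$ a finite set of places of $k$ containing the archimedean ones, and $\cO$ the ring of $S$-integers. Let $H$ be a simply connected, absolutely almost simple algebraic $k$-group.

\begin{definition}\label{def:lattice}
A subgroup $\Gamma\leqslant H(k)$ commensurable with $H(\cO)$ is a \emph{non-uniform higher rank lattice} in $H$ if $H$ is $k$-isotropic and $\sum_{v\in S}{\rm rank}_{k_v}H\geqslant 2$.
\end{definition}

Examples are $\SL_n(\Z)$ for $n\geqslant 3$, ${\rm Sp}_{2n}(\Z)$ for $n\geqslant 2$, $\SL_2(\Z[1/p])$, $\SL_2(\Z[\sqrt2])$, and their subgroups of finite index. By the arithmeticity theorem \cite{Margulis}, every irreducible non-uniform lattice in a connected, centre-free, semisimple Lie group of real rank at least $2$ without compact factors has a subgroup of finite index of this form.

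For a commutative $\Q$-algebra $A$, put $\bH(A)=H(k\otimes_\Q A)$, and let $\iota\colon H(k)\to\bH(A)$ be the natural map. The main theorem reads as follows.

\begin{theorem}\label{th:main}
Let $\Gamma$ be a non-uniform higher rank lattice in $H$, let $G$ be a group of finite Morley rank, and let $\rho\colon\Gamma\to G$ be any homomorphism with infinite image. Then there are a commutative Artinian $\Q$-algebra $A$, interpretable in $G$, and a definable homomorphism
\[
\varphi\colon \bH(A)\longrightarrow G
\]
such that $\rho=\varphi\circ\iota$ on a subgroup of finite index in $\Gamma$. Moreover, $\Z$ is dense in the additive group of $A$, and the image of $\varphi$ is the connected component of the definable closure of $\rho(\Gamma)$.
\end{theorem}

The ring $A$ cannot always be taken to be a product of fields. In contrast with the classical situation, the closure of $\rho(\Gamma)$ may have an infinite abelian normal subgroup (Example~\ref{ex:dual}).

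Write $X$ for the simply connected Chevalley group of the same absolute type as $H$. For simple targets we get a characterisation of the algebraic groups in characteristic $0$.

\begin{corollary}\label{cor:simple}
An infinite simple group $G$ of finite Morley rank is an algebraic group over an algebraically closed field of characteristic $0$ if and only if some non-uniform higher rank lattice has a dense homomorphic image in $G$. If the lattice lies in $H$, then $G\cong X(K)/Z(X(K))$ for such a field $K$.
\end{corollary}

The theorem also applies without any density assumption. Let $r(X)$ be the least codimension of a proper closed subgroup of $X$ in characteristic $0$; thus $r(\SL_n)=n-1$.

\begin{corollary}\label{cor:actions}
Let $\Gamma$, $G$ and $\rho$ be as in Theorem~\ref{th:main}.
\begin{enumerate}[(1)]
\item $G$ has a definable section $X(K)/Z(X(K))$ with $K$ algebraically closed of characteristic $0$. In particular, $G$ is neither of degenerate nor of even type.
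\item If $G$ acts definably on a set $Y$, and $\Gamma$ induces an infinite group of permutations of $Y$, then $\rk(Y)\geqslant r(X)$.
\end{enumerate}
\end{corollary}

Part (2) is an analogue of Zimmer's conjecture for definable actions; compare the theorem of Cantat and Xie on birational actions \cite{CX}. The bound is attained by complex homogeneous spaces.

For $G={\rm GL}_n(\C)$ with the structure of the pure field, Theorem~\ref{th:main} is the classical superrigidity theorem for non-uniform lattices \cite{BMS,Serre,Raghunathan,Margulis}. The new point is that $G$ is not assumed to have a linear representation, a topology or a field. Several ideas in the proof come from the linear theory. Building a ring out of closures of unipotent subgroups is the method of Rapinchuk \cite{Rapinchuk}, which develops that of Steinberg \cite{Steinberg85}. Playing the arithmetic points of a Levi subgroup against the big cell goes back to Serre \cite{Serre} for $\SL_2$, and is used for maximal parabolic subgroups in Venkataramana's work on the congruence kernel \cite{Venky1,Venky2}. Proposition~\ref{prop:central} is a version for rings of a theorem of Alt\i nel and Cherlin \cite{AC}.

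We do not settle Conjecture~\ref{conj:CZ}, nor the pseudofiniteness of the fixed points of generic automorphisms. Uniform lattices and lattices in positive characteristic are not treated.

Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:arith} contains two lemmas on arithmetic groups, and Section~\ref{sec:rings} studies the rings which occur in Theorem~\ref{th:main}. The theorem and its corollaries are proved in Section~\ref{sec:proof}, and Section~\ref{sec:concluding} lists some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$, $S$, $\cO$, $H$ and $\Gamma$ are as in Definition~\ref{def:lattice}. We write $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Arithmetic groups}

For the first three items below, see \cite[Chapters 4 and 5]{PR}. The last is Margulis' normal subgroup theorem \cite[Chapter VIII]{Margulis}.

\begin{fact}\label{fact:arith}\
\begin{enumerate}[(1)]
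\item $\Gamma$ is Zariski dense in $H$, and $y\Gamma y^{-1}$ is commensurable with $\Gamma$ for every $y\in H(k)$.
\item Surjective $k$-homomorphisms take $S$-arithmetic subgroups to $S$-arithmetic subgroups. If $P=U\rtimes L$ is a decomposition over $k$ of a subgroup of $H$, then $(\Gamma\cap U)(\Gamma\cap L)$ has finite index in $\Gamma\cap P$. Every unipotent element of $H(k)$ has a positive power in $\Gamma$.
\item If $Y\leqslant H$ is a connected $k$-subgroup with no non-trivial $k$-characters, then $\Gamma\cap Y$ is a lattice in $\prod_{v\in S}Y(k_v)$.
\item Every infinite normal subgroup of $\Gamma$ has finite index.
\end{enumerate}
\end{fact}

As $H$ is isotropic, we may fix opposite maximal proper parabolic $k$-subgroups
\[
P^+=U^+\rtimes L,\qquad P^-=U^-\rtimes L .
\]
The group of $k$-characters of $L$ has rank one. The simple relative root attached to $P^+$ gives a grading $\fh=\bigoplus_{j\in\Z}\fh_j$ of the Lie algebra of $H$ over $k$. Here $\fh_0$ is the Lie algebra of $L$, and $\fu^\pm=\bigoplus_{j>0}\fh_{\pm j}$ is that of $U^\pm$.

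\begin{fact}\label{fact:parabolic}\
\begin{enumerate}[(1)]
\item The product map $U^-\times L\times U^+\to H$ is a $k$-isomorphism onto an open subvariety $\Omega$.
\item $\fu^\pm$ is generated by $\fh_{\pm1}$. The $L$-modules $\fh_1$ and $\fh_{-1}$ are dual to each other and irreducible over $k$.
\end{enumerate}
\end{fact}

For the last assertion, recall that over an algebraic closure $\fh_1$ is a sum of pairwise non-isomorphic irreducible $L$-modules, one for each absolute simple root of degree one \cite{ABS}. By maximality of $P^+$, these roots form one Galois orbit.

Bold letters denote restriction of scalars from $k$ to $\Q$. Thus $\bU^\pm(A)=U^\pm(k\otimes_\Q A)$ and $\bL(A)=L(k\otimes_\Q A)$. The exponential map identifies $\bU^\pm(A)$ with $\fu^\pm\otimes_\Q A$ under the Campbell--Hausdorff product.

\subsection{Chevalley groups over rings}

Over the field $\Qa$ of algebraic numbers, $\bH$ is a direct product of copies of $X$. We use the usual root elements $x_\alpha(a)$ of this split group, and put
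\begin{equation}\label{eq:h}
w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-t^{-1})x_\alpha(t),\qquad h_\alpha(t)=w_\alpha(t)w_\alpha(1)^{-1}.
\end{equation}

\begin{fact}\label{fact:chevalley}
Let $A$ be a finite product of commutative local $\Qa$-algebras.
\begin{enumerate}[(1)]
\item \emph{(\cite{Abe}).} $\bH(A)$ is generated by the subgroups $x_\alpha(A)$.
\item The big Bruhat cell $\Omega_0$ is open in $\bH$. With the order of the factors fixed, the elements of $\Omega_0(A)$ are uniquely written as
\[
\prod_{\alpha<0}x_\alpha(a_\alpha)\prod_{\alpha\ {\rm simple}}h_\alpha(t_\alpha)\prod_{\alpha>0}x_\alpha(a_\alpha),\qquad a_\alpha\in A,\ t_\alpha\in A^\times .
\]
\item Every central extension of the abstract group $\bH(\Qa)$ splits.
\end{enumerate}
\end{fact}

Item (3) combines the following results. By Steinberg \cite[\S7]{Steinberg} and Matsumoto \cite{Matsumoto}, the Schur multiplier of the perfect group $X(\Qa)$ is $K_2(\Qa)$. This includes the symplectic types and $\SL_2$, since every element of $\Qa$ is a square. The group $K_2(\Qa)$ is torsion \cite{Garland} and uniquely divisible \cite{BassTate}, hence trivial. The property passes to finite direct products of perfect groups.

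\subsection{Groups of finite Morley rank}

Our groups may carry additional structure, and \emph{definable} means interpretable with parameters. For a subgroup $\Lambda$, we denote by $\overline\Lambda$ its definable closure, that is, the smallest definable subgroup containing it. We call $\cc\Lambda$ the \emph{connected closure} of $\Lambda$. A definable subset of a group is \emph{generic} if it has full rank. The following basic facts can be found in \cite{BN} and \cite[Chapter I]{ABC}.

\begin{fact}\label{fact:fmr}
In groups of finite Morley rank, the following hold.
\begin{enumerate}[(1)]
\item Commensurable subgroups have the same connected closure, and $\Lambda\cap\cc\Lambda$ is dense in $\cc\Lambda$. Definable closure commutes with definable homomorphisms and preserves nilpotency. If $\Theta$ normalises $\Lambda$, then $\overline\Theta$ normalises $\overline\Lambda$ and $\cc\Lambda$.
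\item Any two generic subsets of a connected group meet. In particular, a generic subset generates the group.
\item \emph{(Zilber's indecomposability theorem).} If $M$ is a definable connected subgroup and $Y$ is any subset, then $[M,Y]$ is definable and connected. Its elements are products of boundedly many commutators $[g,y]^{\pm1}$ with $g\in M$, $y\in Y$.
\item A $p$-element of a definable quotient lifts to a $p$-element. In particular, definable quotients of torsion-free groups are torsion-free.
\item A torsion-free group is connected and uniquely divisible.
\item \emph{(Macintyre).} An infinite definable field is algebraically closed.
\end{enumerate}
\end{fact}

Item (1) will be used without comment. The next lemma is folklore.

\begin{lemma}\label{lemma:generic}
Let $\Lambda$ be a dense subgroup of a group $E$ of finite Morley rank, and let $D\subseteq E$ be definable. If finitely many left translates of $D$ cover $\Lambda$, then $D$ is generic.
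\end{lemma}

\begin{proof}
Choose a definable set $Y$ with $\Lambda\subseteq Y\subseteq E$ of least rank and, subject to that, of least degree. Then $\rk(Y)\leqslant\rk(D)$. For $\lambda\in\Lambda$, the set $Y\cap\lambda Y$ also contains $\Lambda$, so $\rk(Y\triangle\lambda Y)<\rk(Y)$. The elements $g\in E$ with $\rk(Y\triangle gY)<\rk(Y)$ form a definable subgroup, which must therefore be $E$. Hence
\[
\{(g,y)\in E\times Y: gy\in Y\}
\]
has rank $\rk(E)+\rk(Y)$. This set embeds in $Y\times Y$ by $(g,y)\mapsto(y,gy)$. So $\rk(E)\leqslant\rk(Y)$.
\end{proof}

\section{Results on arithmetic groups}\label{sec:arith}

The higher rank assumption provides enough elements in the Levi subgroup $L$. We need this in the following form.

\begin{lemma}\label{lemma:xi}
Fix a sign, and let $\Lambda$ have finite index in $\Gamma\cap L$. There is an element $\xi=\sum n_i\lambda_i$ of the group ring $\Z\Lambda$, with $\sum n_i=0$, which acts on $\fh_{\pm1}$ as multiplication by a positive integer.
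\end{lemma}

\begin{proof}
We first check that $\Gamma\cap L$ is infinite. If $|S|\geqslant2$, then $\cO^\times$ is infinite, and $L$ contains a non-trivial $k$-split torus. If $S=\{v\}$, then $L$ has $k_v$-rank at least $2$. The identity component $Y$ of the common kernel of its $k$-characters then has positive $k_v$-rank. So $Y(k_v)$ is not compact, and $\Gamma\cap Y$ is infinite by Fact~\ref{fact:arith}(3).

Let $L_0\neq1$ be the identity component of the Zariski closure of $\Lambda$. The group $L(k)$ commensurates $\Lambda$ and is Zariski dense in $L$. Thus $L_0$ is a normal $k$-subgroup of $L$, and in particular it is reductive.

Suppose that $L_0$ fixes a non-zero vector of $\fh_{\pm1}$. By Fact~\ref{fact:parabolic}(2), it then centralises both $\fh_1$ and $\fh_{-1}$. The subalgebra these generate contains $\fu^+$ and $\fu^-$ and is normalised by $\fh_0$. It is therefore an ideal, hence all of $\fh$. So $L_0$ is central in $H$, which is absurd. We conclude that $\fh_{\pm1}$ is a semisimple $k\Lambda$-module without non-zero fixed vectors.

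Let $R$ be the image of $\Q\Lambda$ in ${\rm End}_k(\fh_{\pm1})$. Its radical spans a nilpotent ideal of the semisimple algebra $kR$, so $R$ is semisimple. The image of the augmentation ideal of $\Q\Lambda$ is thus $R(1-e)$ for a central idempotent $e$. The image of $e$ consists of fixed vectors, so $e=0$. Hence some element of the augmentation ideal acts as the identity, and we clear denominators.
\end{proof}

\begin{lemma}\label{lemma:abelianisation}
Fix a sign, and let $\Delta$ have finite index in $\Gamma\cap U^\pm$. The natural homomorphism $\Delta/\Delta'\to\fh_{\pm1}$ has finite kernel, and $\Delta/\Delta'\Delta^n$ is finite for every $n\geqslant1$.
\end{lemma}

\begin{proof}
Take the sign $+$. Let $U_j$ be the subgroup with Lie algebra $\bigoplus_{i\geqslant j}\fh_i$. By Fact~\ref{fact:arith}(2), the image $\Delta_j$ of $\Delta\cap U_j$ in $(U_j/U_{j+1})(k)=\fh_j$ is commensurable with an $\cO$-lattice, that is, a finitely generated $\cO$-submodule of full rank. Multiplying this lattice by a suitable integer, we find an $\cO$-lattice $\Sigma_j$ of finite index in $\Delta_j$.

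Commutators induce the Lie bracket on these layers. So the image of $\Delta'\cap U_{j+1}$ in $\Delta_{j+1}$ contains the additive span of $[\Sigma_1,\Sigma_j]$. This span is an $\cO$-lattice in $\fh_{j+1}$, and thus has finite index in $\Delta_{j+1}$. It follows that $\Delta'$ has finite index in $\Delta\cap U_2$, which is the first assertion. The second follows because $\Delta_1/n\Delta_1$ is finite.
\end{proof}

\section{Rings in which the integers are dense}\label{sec:rings}

In this section everything is definable in a fixed group of finite Morley rank.

\begin{definition}
A non-zero definable commutative $\Q$-algebra $A$ is \emph{$\Z$-dense} if $\Z\cdot1$ is dense in $(A,+)$.
\end{definition}

\begin{lemma}\label{lemma:rings}\
\begin{enumerate}[(1)]
\item In a non-zero definable associative unital $\Q$-algebra, the additive definable closure of $\Z\cdot 1$ is a $\Z$-dense subring.
\item A $\Z$-dense ring is a finite product of local Artinian rings with algebraically closed residue fields. It admits the structure of a $\Qa$-algebra.
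\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the closure $A$. It is central, since the centre is a definable subgroup containing $1$. It is a $\Q$-subspace by Fact~\ref{fact:fmr}(5). For $a\in A$, the definable subgroup $\{b: ab\in A\}$ contains $1$, hence contains $A$.

(2) Finitely generated ideals are definable and, being torsion-free, connected. So the rank bounds the length of their chains, and the ring has finite length. It is therefore a finite product of local Artinian rings. The residue fields are definable, hence algebraically closed. By Hensel's lemma each factor contains a copy of $\Qa$.
\end{proof}

Over such rings, linearity is automatic.

\begin{lemma}\label{lemma:modules}
Let $A$ be $\Z$-dense.
\begin{enumerate}[(1)]
\item Definable subgroups of definable $A$-modules are submodules, and definable additive maps between definable $A$-modules are $A$-linear.
\item If a definable abelian group is a finite sum of definable homomorphic images of definable $A$-modules, then it is itself a definable $A$-module.
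\item If $\Delta$ has finite index in $\Gamma\cap U^\pm$, then $\iota(\Delta)$ is dense in $\bU^\pm(A)$.
\item For any $\Qa$-algebra structure on $A$, the group $\bH(\Qa)$ is dense in $\bH(A)$. No proper definable subgroup of $\bH(A)$ contains both $\bU^+(A)$ and $\bU^-(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $w$ lies in a definable subgroup $W_0$, then $\{a:aw\in W_0\}$ is a definable subgroup of $A$ containing $1$. The same holds for $\{a:f(aw)=af(w)\}$ when $f$ is definable and additive.

(2) The group is a quotient of a definable $A$-module by a definable subgroup, and (1) applies.

(3) For $y\in\fu^\pm$, the set of $a\in A$ with $\exp(y\otimes a)\in\overline{\iota(\Delta)}$ is a definable subgroup. It contains a positive integer by Fact~\ref{fact:arith}(2), so it is $A$ by (1). The elements $\exp(y\otimes a)$ generate $\bU^\pm(A)$.

(4) The closure of $x_\alpha(\Z)$ is $x_\alpha(A)$, so the first assertion follows from Fact~\ref{fact:chevalley}(1). The subgroup generated by $\bU^+(\Qa)$ and $\bU^-(\Qa)$ is also normalised by $\bL(\Qa)$, hence is normal in $\bH(\Qa)$. It meets each simple factor in a non-central subgroup. So it equals $\bH(\Qa)$, and the second assertion follows.
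\end{proof}

\begin{propo}\label{prop:central}
Let $A$ be $\Z$-dense, let $E$ be a perfect definable group, and let $\pi\colon E\to\bH(A)$ be a definable surjective homomorphism with central kernel. Then $\pi$ is an isomorphism.
\end{propo}

\begin{proof}
Regard $A$ as a $\Qa$-algebra, and put $N=\ker\pi$. By Fact~\ref{fact:chevalley}(3), there is a homomorphic section $s\colon\bH(\Qa)\to E$. We compare $s$ with a definable section.

For $a\in A$, let $\tilde x_\alpha(a)$ be the commutator of a lift of $h_\alpha(2)$ with a lift of $x_\alpha(a/3)$. As $N$ is central, this does not depend on the lifts, and so it is a definable function of $a$. Since $[h_\alpha(2),x_\alpha(a/3)]=x_\alpha(a)$, it is a lift of $x_\alpha(a)$. For $a\in\Qa$ we may use the lifts given by $s$, and so $\tilde x_\alpha(a)=s(x_\alpha(a))$.

Now replace every $x_\alpha$ by $\tilde x_\alpha$ in \eqref{eq:h} and in Fact~\ref{fact:chevalley}(2). This gives a definable section $\sigma\colon\Omega_0(A)\to E$ which agrees with $s$ on $\Omega_0(\Qa)$.

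Let $E_1$ be the definable closure of $s(\bH(\Qa))$. It is connected, because $\bH(\Qa)$ is generated by divisible subgroups. Finitely many translates of $\Omega_0(\Qa)$ cover $\bH(\Qa)$. By Lemma~\ref{lemma:generic}, the set $D=E_1\cap\sigma(\Omega_0(A))$ is generic in $E_1$. If $n\in N\cap E_1$, then $D$ meets $Dn$. But $\pi$ is injective on $D$, so $n=1$.

Finally, $\pi(E_1)=\bH(A)$ by Lemma~\ref{lemma:modules}(4). So $E=E_1\times N$, and $N=1$ because $E$ is perfect.
\end{proof}

The following example shows that nilpotent elements have to be allowed. The use of a derivation is borrowed from Borel and Tits \cite[\S8]{BorelTits}.

\begin{example}\label{ex:dual}
Let $A=\C[\varepsilon]$, where $\varepsilon^2=0$, in the pure language of rings. This structure is interpretable in the field $\C$. So the closure of $\Z$ is a complex subspace, and equals $\C\cdot1$ or $A$. It is invariant under all ring automorphisms. If $\partial$ is a non-zero derivation of $\C$, the automorphism $a+b\varepsilon\mapsto a+(b+\partial a)\varepsilon$ moves $\C\cdot1$. Hence $A$ is $\Z$-dense.

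By Lemma~\ref{lemma:modules}, $\SL_3(\Z)$ is dense in the connected group $\SL_3(A)$, with the structure induced from $A$. This group has an infinite abelian normal subgroup, so it is not a quotient of a finite product of groups $\SL_3(K)$ with $K$ a field.
\end{example}

\section{Proof of the main theorem}\label{sec:proof}

We begin by deducing the corollaries from Theorem~\ref{th:main}. By Lemma~\ref{lemma:rings}(2), $\bH(A)$ is definably a finite direct product of groups $X(B)$, where $B$ is a local $\Z$-dense ring. Each $X(B)$ is perfect, by Fact~\ref{fact:chevalley}(1). If $K$ is the residue field of $B$, then $K$ is algebraically closed and $\Z$-dense, and $X(B)\to X(K)$ is surjective with nilpotent kernel.

\begin{proof}[Proof of Corollary~\ref{cor:simple} from Theorem~\ref{th:main}]
If $\rho(\Gamma)$ is dense, then $\varphi$ is surjective. As $G$ is simple, some factor $X(B)$ maps onto $G$, and its nilpotent normal subgroups map trivially. So $G$ is a simple quotient of $X(K)$, namely $X(K)/Z(X(K))$.

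Conversely, let $G=X(K)/Z(X(K))$ with $K$ algebraically closed of characteristic $0$. Each root subgroup is definable, and is the additive group of a definable field isomorphic to $K$. Such a group has no proper non-trivial definable subgroup \cite[Corollary 3.3]{Poizat}. So the closure of the image of $X(\Z[1/2])$ contains all root subgroups, and equals $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions} from Theorem~\ref{th:main}]
(1) Some factor $X(B)$ has non-trivial image under $\varphi$. This image is perfect, so it is not the image of the nilpotent kernel of $X(B)\to X(K)$. It therefore has $X(K)/Z(X(K))$ as a definable quotient. By Fact~\ref{fact:fmr}(4), $G$ has $2$-elements of unbounded order, which excludes the degenerate and even types.

(2) We may assume that $G$ acts faithfully. Then some factor $F=X(B)$ moves a point of $Y$. Let $J<F$ be the stabiliser of this point, and let $J_0$ be its image in $X(K)$. It suffices to show that $\rk(F/J)\geqslant r(X)$. This is clear if $J_0$ is not Zariski dense.

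Suppose that $J_0$ is proper and Zariski dense. If it contained a unipotent element $\exp(y)\neq1$, it would contain $\exp(Ky)$. The $J_0$-conjugates of this subgroup generate a closed connected normal subgroup of $X(K)$, so we would have $J_0=X(K)$. Hence a maximal unipotent subgroup acts freely on $X(K)/J_0$. Its dimension is the codimension of a Borel subgroup, which is at least $r(X)$.

Suppose finally that $J_0=X(K)$. A composition series of the maximal ideal of $B$ filters the kernel of $F\to X(K)$ by congruence subgroups. Each factor is the adjoint module of $X(K)$. The subgroup which $J$ induces on a factor is definable and $X(K)$-invariant. By Lemma~\ref{lemma:modules}(1) and irreducibility, it is zero or the whole factor. As $J\neq F$, it is zero at least once, and $\rk(F/J)\geqslant\dim X$.
\end{proof}

\subsection{Set-up and strategy}

Let $\rho\colon\Gamma\to G$ be as in Theorem~\ref{th:main}. Its kernel is finite, by Fact~\ref{fact:arith}(4). We are free to replace $\Gamma$ by a subgroup of finite index. There are three steps.
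\begin{enumerate}[(1)]
\item We construct $A$ and extend $\rho$ to the two groups $\bU^\pm(A)$ (Section~\ref{subsec:ring}).
\item We form the connected closure $E$ of the image of $\Gamma$ in $G\times\bH(A)$, and show that $E$ has a generic big cell (Sections~\ref{subsec:graph} and~\ref{subsec:cell}).
\item We deduce that $E\to\bH(A)$ is an isomorphism, so that $E$ is the graph of the required map $\varphi$ (Section~\ref{subsec:kernel}).
\end{enumerate}

\subsection{Constructing the ring $A$}\label{subsec:ring}

In the next two lemmas we work with $U=U^+$ and $\fu=\fu^+$; the case of $U^-$ is the same. Put
\[
V=\cc{\rho(\Gamma\cap U)},\qquad M_0=\cc{\rho(\Gamma\cap L)} .
\]
Then $V$ is infinite, connected and nilpotent, and it is normalised by $M_0$. Let $\Delta\leqslant\Gamma\cap U$ and $\Lambda\leqslant\Gamma\cap L$ be the preimages of $V$ and $M_0$. They have finite index, $\Lambda$ normalises $\Delta$, and $\rho(\Delta)$ is dense in $V$. Choose $\xi=\sum n_i\lambda_i\in\Z\Lambda$ as in Lemma~\ref{lemma:xi}, acting on $\fh_1$ as the integer $m\geqslant1$.

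\begin{lemma}\label{lemma:torsionfree}
$V$ is torsion-free.
\end{lemma}

\begin{proof}
Write $W=V/V'$ additively. The homomorphism $\Delta/\Delta'\to W$ is $\Lambda$-equivariant and has dense image. By Lemma~\ref{lemma:abelianisation}, the connected group $W/nW$ has a finite dense subgroup, so it is trivial. Thus $W$ is divisible. By additivity of rank its $n$-torsion subgroup is finite, and is therefore centralised by the connected group $M_0$. Since $\sum n_i=0$, the element $\xi$ kills the torsion subgroup of $W$.

On the other hand, $\xi-m$ kills $\fh_1$. By Lemma~\ref{lemma:abelianisation}, it has finite image on $\Delta/\Delta'$. It acts on $W$ as a definable endomorphism, so its image on $W$ is finite too. That image is connected, hence zero. So $m$ kills the torsion subgroup of $W$. This subgroup is divisible, and hence trivial.

For $j\geqslant2$, the lower central factor $\gamma_j(V)/\gamma_{j+1}(V)$ is generated by the images of the definable homomorphisms $x\mapsto[x,y]$ from $W$, where $y\in\gamma_{j-1}(V)$. These images are connected, so finitely many suffice. The factor is thus a definable quotient of a finite power of $W$, and is torsion-free by Fact~\ref{fact:fmr}(4).
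\end{proof}

So $V$ is a uniquely divisible nilpotent group. By the Mal'cev correspondence \cite[Chapters 9 and 10]{Khukhro}, its underlying set carries a Lie $\Q$-algebra $\fv$ whose Campbell--Hausdorff product is the group law. Addition and bracket are given by fixed expressions in products and rational powers, so they are definable.

The group $U(k)$ is the Mal'cev completion of $\Delta$, by Fact~\ref{fact:arith}(2). Hence $\rho|_\Delta$ extends uniquely to $U(k)$, and gives a homomorphism of Lie $\Q$-algebras
\[
\theta\colon\fu\longrightarrow\fv .
\]
By uniqueness, $\theta$ is $\Lambda$-equivariant. The additive closure of $\theta(\fu)$ is a $\Q$-subspace. It is closed under the bracket, as one sees by taking closures in one variable at a time. It is therefore a definable subgroup of $V$ containing $\rho(\Delta)$. Thus $\theta(\fu)$ is dense in $(\fv,+)$.

\begin{lemma}\label{lemma:scalars}
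The group $(\fv,+)$ is a definable module over some $\Z$-dense ring.
\end{lemma}

\begin{proof}
Let $\fv_1$ be the additive closure of $\theta(\fh_1)$. It is non-zero and $M_0$-invariant. Let $e\in\fv_1^d$ be the image of a $\Q$-basis of $\fh_1$. Its entries generate a dense subgroup of $\fv_1$, so a definable endomorphism of $\fv_1$ is determined by its value at $e$.

Let $I$ be the additive group of endomorphisms of $\fv_1$ generated by the elements $g-1$ with $g\in M_0$. It is closed under composition, since
\[
(g-1)(h-1)=(gh-1)-(g-1)-(h-1).
\]
Apply Fact~\ref{fact:fmr}(3) in $\fv_1^d\rtimes M_0$. We find that $Ie=[M_0,e]$ is definable, and that its elements are sums of boundedly many terms $\pm(g-1)e$. As evaluation at $e$ is injective on $I$, the elements of $I$ are sums of boundedly many terms $\pm(g-1)$. So $I$ is a definable ring acting definably on $\fv_1$.

Its additive group is isomorphic to $Ie$, hence uniquely divisible. The element $\xi$ acts on $\fv_1$ as an element of $I$, and also as the integer $m$. It follows that $I$ contains the identity. By Lemma~\ref{lemma:rings}(1), $\fv_1$ is a definable module over a $\Z$-dense subring of $I$.

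Since $\fh_1$ generates $\fu$, the space $\fu$ is a finite sum of subspaces ${\rm ad}(y_1)\cdots{\rm ad}(y_r)\fh_1$ with $r\geqslant0$ and $y_i\in\fh_1$. Applying $\theta$ and taking closures, we see that $\fv$ is a finite sum of definable homomorphic images of $\fv_1$. Now use Lemma~\ref{lemma:modules}(2).
\end{proof}

\begin{propo}\label{prop:unipotent}
There are a $\Z$-dense ring $A$ and definable homomorphisms $\psi^\pm\colon\bU^\pm(A)\to G$ such that $\psi^\pm\circ\iota=\rho$ on a subgroup of finite index in $\Gamma\cap U^\pm$.
\end{propo}

\begin{proof}
Apply Lemma~\ref{lemma:scalars} to both signs, obtaining maps $\theta^\pm\colon\fu^\pm\to\fv^\pm$ and rings $A^\pm$. Let $A$ be the closure of $\Z\cdot1$ in $A^+\times A^-$. Both $\fv^\pm$ are definable $A$-modules, and their brackets are $A$-bilinear by Lemma~\ref{lemma:modules}(1). So $\theta^\pm$ extends to a homomorphism of Lie $A$-algebras $\fu^\pm\otimes_\Q A\to\fv^\pm$. This map is definable, being $A$-linear on a free module of finite rank. It respects the Campbell--Hausdorff products, and so gives $\psi^\pm$.
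\end{proof}

\subsection{The closure of the graph}\label{subsec:graph}

Fix $A$ and $\psi^\pm$ as in Proposition~\ref{prop:unipotent}, and put
\[
\hr=(\rho,\iota)\colon\Gamma\longrightarrow G\times\bH(A),\qquad E=\cc{\hr(\Gamma)} .
\]
After passing to a subgroup of finite index, $\hr(\Gamma)$ is a dense subgroup of $E$. We use the following notation until the end of the proof.
\begin{enumerate}[(i)]
\item $\pi\colon E\to\bH(A)$ is the second projection, and $N=\ker\pi$.
\item $V^\pm=\cc{\hr(\Gamma\cap U^\pm)}$. By Proposition~\ref{prop:unipotent} and Lemma~\ref{lemma:modules}(3),
\[
V^\pm=\{(\psi^\pm(x),x):x\in\bU^\pm(A)\}.
\]
Thus $\pi$ maps $V^\pm$ isomorphically onto $\bU^\pm(A)$. In particular $N\cap V^\pm=1$, and $\pi$ is surjective by Lemma~\ref{lemma:modules}(4).
\item For $x\in U^\pm(k)$, we denote by $\tilde x$ the unique element of $V^\pm$ with $\pi(\tilde x)=\iota(x)$.
\item $M=\cc{\hr(\Gamma\cap L)}$. Both $M$ and $\hr(\Gamma\cap L)$ normalise $V^\pm$, and $\pi(M)\leqslant\bL(A)$.
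\end{enumerate}

\begin{lemma}\label{lemma:normal}
We have $[V^+,M]=V^+$. The only definable normal subgroup of $E$ containing $V^+$ is $E$ itself, and $E$ is perfect.
\end{lemma}

\begin{proof}
The subgroup $[V^+,M]$ is definable. Identify the abelianisation of $V^+$ with $\fh_1\otimes_\Q A$, and apply Lemma~\ref{lemma:xi} to the preimage of $M$ in $\Gamma\cap L$. For $y\in\fh_1$ we have $\xi y=\sum n_i(\lambda_i-1)y$. So the image of $[V^+,M]$ in the abelianisation contains $\xi\fh_1=\fh_1$. By Lemma~\ref{lemma:modules}(1), this image is everything. Since $V^+$ is nilpotent, $[V^+,M]=V^+$.

A definable normal subgroup containing $V^+$ has infinite normal preimage in $\Gamma$. This preimage has finite index by Fact~\ref{fact:arith}(4), so the subgroup is $E$. This applies to $E'$, which contains $[V^+,M]$.
\end{proof}

\subsection{A generic big cell}\label{subsec:cell}

Most elements of $\Gamma$ factor as $x\ell y$ with $x\in U^-(k)$, $\ell\in L(k)$ and $y\in U^+(k)$, but the factors need not lie in $\Gamma$. We have already lifted $x$ and $y$ to $E$. To control what is left, we follow the conjugates of $L$. For $z\in H(k)$, put
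\[
M(z)=\cc{\hr(\Gamma\cap zLz^{-1})}.
\]
Directly from the definition, for $\gamma\in\Gamma$ and $\ell\in L(k)$,
\begin{equation}\label{eq:M}
M(z\ell)=M(z),\qquad M(\gamma z)=\hr(\gamma)M(z)\hr(\gamma)^{-1}.
\end{equation}

\begin{lemma}\label{lemma:levi}
For $x\in U^\pm(k)$, we have $M(x)=\tilde xM\tilde x^{-1}$.
\end{lemma}

\begin{proof}
For $u\in U^\pm(k)$ and $\lambda\in\Gamma\cap L$, the element $\hr(\lambda)\tilde u\hr(\lambda)^{-1}$ lies in $V^\pm$ and projects to $\iota(\lambda u\lambda^{-1})$. It is therefore the lift of $\lambda u\lambda^{-1}$. Hence
\[
f\colon U^\pm(k)\rtimes(\Gamma\cap L)\longrightarrow E,\qquad f(u\lambda)=\tilde u\,\hr(\lambda),
\]
is a homomorphism. Let $\Delta^\pm$ be the preimage of $V^\pm$ in $\Gamma\cap U^\pm$ under $\hr$. Then $f$ agrees with $\hr$ on $\Delta^\pm(\Gamma\cap L)$, which has finite index in $\Gamma\cap P^\pm$ by Fact~\ref{fact:arith}(2).

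By Fact~\ref{fact:arith}(1), the subgroups
\[
\Gamma\cap xLx^{-1}\qquad\text{and}\qquad x(\Gamma\cap L)x^{-1}=x\Gamma x^{-1}\cap xLx^{-1}
\]
of $P^\pm(k)$ are commensurable. So they have a common subgroup $\Theta$ of finite index on which $f=\hr$. The connected closure of $\hr(\Theta)$ is $M(x)$. The connected closure of $f(\Theta)$ is that of $\tilde x\,\hr(\Gamma\cap L)\,\tilde x^{-1}$, namely $\tilde xM\tilde x^{-1}$.
\end{proof}

Define
\[
C=N_E(M)\cap\pi^{-1}(\bL(A)).
\]

\begin{propo}\label{prop:cell}
The set $V^-CV^+$ is generic in $E$.
\end{propo}

\begin{proof}
Let $\gamma\in\Gamma\cap\Omega$. By Fact~\ref{fact:parabolic}(1), $\gamma=x\ell y$ with $x\in U^-(k)$, $\ell\in L(k)$ and $y\in U^+(k)$. By \eqref{eq:M} and Lemma~\ref{lemma:levi},
\[
\hr(\gamma)\,\tilde y^{-1}M\tilde y\,\hr(\gamma)^{-1}=M(\gamma y^{-1})=M(x\ell)=\tilde xM\tilde x^{-1}.
\]
So $c=\tilde x^{-1}\hr(\gamma)\tilde y^{-1}$ normalises $M$. Also $\pi(c)=\iota(\ell)$. Thus $c\in C$ and $\hr(\gamma)\in V^-CV^+$.

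The complement in $H$ of the union of the translates $\gamma\Omega$, for $\gamma\in\Gamma$, is closed and $\Gamma$-invariant. By Zariski density it is empty. As $H$ is a Noetherian space, finitely many of these translates cover $H$. Consequently finitely many translates of $V^-CV^+$ cover $\hr(\Gamma)$, and Lemma~\ref{lemma:generic} applies.
\end{proof}

\subsection{Removing the kernel}\label{subsec:kernel}

\begin{lemma}\label{lemma:N-normalises}
$N$ normalises $M$.
\end{lemma}

\begin{proof}
The product map $\bU^-(A)\times\bL(A)\times\bU^+(A)\to\bH(A)$ is injective by Fact~\ref{fact:parabolic}(1). Since $\pi$ is injective on $V^\pm$, the product map
\[
V^-\times\pi^{-1}(\bL(A))\times V^+\longrightarrow E
\]
is injective as well. Suppose that $n\in N\setminus C$. Then $V^-nCV^+$ and $V^-CV^+$ are disjoint and have the same rank. Both are generic by Proposition~\ref{prop:cell}, which contradicts the connectedness of $E$. So $N\leqslant C$.
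\end{proof}

\begin{propo}\label{prop:N-central}
$N$ is central in $E$.
\end{propo}

\begin{proof}
Put $N_0=N\cap M$. As $M$ normalises $V^\pm$, we have $[N_0,V^\pm]\leqslant N\cap V^\pm=1$. Also $C$ normalises $N_0$. The generic set $V^-CV^+$ generates $E$, so $N_0$ is normal in $E$. Its centraliser is then a definable normal subgroup containing $V^+$. By Lemma~\ref{lemma:normal}, $N_0\leqslant Z(E)$.

Since $N$ is normal, Lemma~\ref{lemma:N-normalises} shows that it normalises every conjugate of $M$. The $V^+$-conjugates of $M$ generate $[V^+,M]M=V^+M$. Hence
\[
[N,V^+]\leqslant N\cap V^+M .
\]
If $vg\in N$ with $v\in V^+$ and $g\in M$, then $\pi(v)\in\bU^+(A)\cap\bL(A)=1$, so $v=1$. Thus $N\cap V^+M=N_0$, and $V^+$ centralises $N/N_0$.

The centraliser of $N/N_0$ in $E$ is definable and normal, so it is $E$, again by Lemma~\ref{lemma:normal}. We obtain $[[N,E],E]=1$. Since $E$ is perfect, the three subgroups lemma gives $[N,E]=1$.
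\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lemma:normal} and Proposition~\ref{prop:N-central}, $\pi\colon E\to\bH(A)$ is a perfect definable central extension. It is an isomorphism by Proposition~\ref{prop:central}. Let $\varphi$ be $\pi^{-1}$ followed by the projection to $G$. Then $\varphi$ is definable, and $\varphi(\iota(\gamma))=\rho(\gamma)$ whenever $\hr(\gamma)\in E$. Its image is the projection of $E$, which is $\cc{\rho(\Gamma)}$. The ring $A$ is $\Z$-dense by construction, and Artinian by Lemma~\ref{lemma:rings}(2).
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{Recognition by finitely many equations}

The groups $X(\Z[1/2])$ are finitely presented \cite[Chapter 5]{PR}. So Corollary~\ref{cor:simple} attaches to each Lie type a finite system of group equations with the following property. An infinite simple group of finite Morley rank is algebraic of that type, in characteristic $0$, exactly when some solution of the system generates a dense subgroup. Nothing need be known about the definable subgroups. We have no method for producing such a solution in an unknown group.

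\subsection{Other lattices and other targets}

The proof needs opposite parabolic $k$-subgroups, and Section~\ref{subsec:ring} needs characteristic $0$.

\begin{question}
Does Theorem~\ref{th:main} hold for uniform lattices of higher rank? What is its analogue over global function fields?
\end{question}

Finiteness of the rank is essential to our construction of the ring in Lemma~\ref{lemma:scalars}, where it bounds the lengths of sums.

\begin{question}
Does Theorem~\ref{th:main} hold when $G$ is only assumed to be $\omega$-stable?
\end{question}

\begin{thebibliography}{99}

\bibitem{Abe} E.~Abe, Chevalley groups over local rings, \emph{T\^ohoku Math. J.} 21 (1969), 474--494.

\bibitem{ABC} T.~Alt\i nel, A.~V.~Borovik and G.~Cherlin, \emph{Simple Groups of Finite Morley Rank}, Math. Surveys Monogr. 145, Amer. Math. Soc., 2008.

\bibitem{AC} T.~Alt\i nel and G.~Cherlin, On central extensions of algebraic groups, \emph{J. Symbolic Logic} 64 (1999), 68--74.

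\bibitem{ABS} H.~Azad, M.~Barry and G.~Seitz, On the structure of parabolic subgroups, \emph{Comm. Algebra} 18 (1990), 551--562.

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the congruence subgroup problem for $\SL_n$ ($n\geqslant3$) and ${\rm Sp}_{2n}$ ($n\geqslant2$), \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

\bibitem{BassTate} H.~Bass and J.~Tate, The Milnor ring of a global field, in \emph{Algebraic $K$-theory II}, Lecture Notes in Math. 342, Springer, 1973, 349--446.

\bibitem{BorelTits} A.~Borel and J.~Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, \emph{Ann. of Math.} 97 (1973), 499--571.

\bibitem{BN} A.~V.~Borovik and A.~Nesin, \emph{Groups of Finite Morley Rank}, Oxford Logic Guides 26, Oxford University Press, 1994.

\bibitem{CX} S.~Cantat and J.~Xie, Algebraic actions of discrete groups: the $p$-adic method, \emph{Acta Math.} 220 (2018), 239--295.

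\bibitem{Frecon} O.~Fr\'econ, Simple groups of Morley rank $3$ are algebraic, \emph{J. Amer. Math. Soc.} 31 (2018), 643--659.

\bibitem{Garland} H.~Garland, A finiteness theorem for $K_2$ of a number field, \emph{Ann. of Math.} 94 (1971), 534--548.

\bibitem{Hrushovski} E.~Hrushovski, Pseudo-finite fields and related structures, in \emph{Model Theory and Applications}, Quad. Mat. 11, Aracne, 2002, 151--212.

\bibitem{Karhumaki} U.~Karhum\"aki, Fixed point subgroups of a supertight automorphism, arXiv:2401.14222.

\bibitem{KU} U.~Karhum\"aki and P.~U\u{g}urlu Kowalski, Small groups of finite Morley rank with a supertight automorphism, arXiv:2012.09582.

\bibitem{Khukhro} E.~I.~Khukhro, \emph{$p$-Automorphisms of Finite $p$-Groups}, London Math. Soc. Lecture Note Ser. 246, Cambridge University Press, 1998.

\bibitem{KoU} P.~Kowalski and P.~U\u{g}urlu Kowalski, On generic and supertight automorphisms, arXiv:2604.20415.

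\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Matsumoto} H.~Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, \emph{Ann. Sci. \'Ecole Norm. Sup.} 2 (1969), 1--62.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{Poizat} B.~Poizat, \emph{Stable Groups}, Math. Surveys Monogr. 87, Amer. Math. Soc., 2001.

\bibitem{Raghunathan} M.~S.~Raghunathan, On the congruence subgroup problem, \emph{Publ. Math. IH\'ES} 46 (1976), 107--161.

\bibitem{Rapinchuk} I.~A.~Rapinchuk, On linear representations of Chevalley groups over commutative rings, \emph{Proc. London Math. Soc.} 102 (2011), 951--983.

\bibitem{Serre} J.-P.~Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, \emph{Ann. of Math.} 92 (1970), 489--527.

\bibitem{Steinberg} R.~Steinberg, \emph{Lectures on Chevalley Groups}, Yale University, 1968.

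\bibitem{Steinberg85} R.~Steinberg, Some consequences of the elementary relations in $\SL_n$, \emph{Contemp. Math.} 45 (1985), 335--350.

\bibitem{Tent} K.~Tent, From the Cherlin--Zilber conjecture via sharply $2$-transitive groups to the Burnside problem, arXiv:2606.18207.

\bibitem{Ugurlu} P.~U\u{g}urlu, Pseudofinite groups as fixed points in simple groups of finite Morley rank, \emph{J. Pure Appl. Algebra} 217 (2013), 892--900.

\bibitem{Venky1} T.~N.~Venkataramana, Centrality of the congruence subgroup kernel of higher rank non-uniform arithmetic groups, arXiv:2108.09006.

\bibitem{Venky2} T.~N.~Venkataramana, Unipotent generators for arithmetic groups, arXiv:2201.00306.

\end{thebibliography}

\end{document}
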